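# Generic solutions of the cubic NLS on the two-torus have unbounded low Sobolev norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<s<1/24$. We prove that a Baire-generic solution of the defocusing cubic nonlinear Schrödinger equation in $H^s(\mathbb T^2)$ has unbounded $H^s$ norm, and exceeds a power of $\log t$ along a sequence of times. In this range this proves the conjecture, stated by Hani, that unbounded orbits exist and are abundant. The same conclusion holds on a residual set of rectangular tori. The main step shows that a small, fast wave packet decouples from an arbitrary large solution for a polynomially long time, with no stability assumption on that solution.

## 1. Introduction

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, with normalized measure, consider

$$i\partial_tu+\Delta u=|u|^2u. \tag{1}$$

Write $\langle n\rangle=(1+|n|^2)^{1/2}$ and $\|u\|_{H^s}^2=\sum_n\langle n\rangle^{2s}|\hat u(n)|^2$. Equation (1) is globally well-posed in $H^s$ for every $s>0$. The local theory is due to Bourgain [1] and the global theory to Herr and Kwak [15]. Mass and energy bound the $L^2$ and $H^1$ norms.

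Bourgain [2] asked whether higher Sobolev norms can be unbounded in time. Colliander, Keel, Staffilani, Takaoka and Tao [8] also raised the question of whether such growth is generic. Hani [13, §1] states the expectation that, for $s>0$ and $s\ne1$, unbounded orbits in $H^s(\mathbb T^2)$ "exist and are abundant". He proposed to prove this by establishing *long-time strong instability* near a dense set of data. This means that arbitrarily small perturbations of such data reach arbitrarily large norm.

### Previous results

- Strong instability near $0$ was proved in [8] for $s>1$. It extends to $0<s<1$ (see [13]). Guardia and Kaloshin [12] obtained time estimates.
- For $0<s<1$, Hani [13] proved strong instability near plane waves. Guardia, Hani, Haus, Maspero and Procesi [11] proved it near a Cantor family of small finite-gap tori of the one-dimensional equation.
- Unbounded orbits were constructed for modified nonlinearities in [13], and on $\mathbb R\times\mathbb T^2$ in [14]. They are generic for the integrable Szegő equation [9]. Giuliani and Guardia [10] obtained large finite growth on irrational tori.
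- Chen [7] recently answered Bourgain's existence question. For each $s>1$ he constructs solutions of (1) whose $H^s$ norm tends to infinity. These specially constructed solutions have finite energy, so they are bounded in $H^s$ for $s\le1$.

To my knowledge, genericity of unbounded orbits for (1) was not known for any $s$, and no unbounded orbit was known for any $s<1$.

### New results

Fix $0<s<1/24$. There is $c=c(s)>0$ for which the following three theorems hold with $\ell(t)=\log^c(e+|t|)$.

**Theorem 1 (instability near every datum).** For every $u_*\in H^s(\mathbb T^2)$ and all $\delta,K>0$, there are a trigonometric polynomial $u_0$ and a time $T>0$ such that the solution of (1) with datum $u_0$ satisfies

$$\|u_0-u_*\|_{H^s}<\delta,\qquad \|u(T)\|_{H^s}>K\ell(T).$$

**Theorem 2 (generic growth).** For all data in a dense $G_\delta$ subset of $H^s(\mathbb T^2)$,

$$\limsup_{t\to+\infty}\frac{\|u(t)\|_{H^s}}{\ell(t)}=\limsup_{t\to-\infty}\frac{\|u(t)\|_{H^s}}{\ell(t)}=\infty. \tag{2}$$

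**Theorem 3 (other tori).** Replace $\Delta$ by $\partial_1^2+\theta^2\partial_2^2$. There is a dense $G_\delta$ set of $\theta>0$, containing all positive rationals, with the following property. For all data in a dense $G_\delta$ subset of $H^s$, the solution is global and satisfies (2). In particular, this holds on uncountably many irrational tori.

These theorems do not cover the whole conjectured range: I do not prove genericity for any $s\ge1/24$.

### The idea

The starting point is Carles's asymptotic decoupling of wave packets [4], which builds on [6]. Packets separated in phase space evolve independently. Each acquires a classical phase, and its envelope solves its own nonlinear equation. In [4], dispersion on $\mathbb R^3$ makes this description uniform in time. We use this idea, but no theorem from [4].

Here one of the two waves is an arbitrary background $v$. The other is a small packet that moves very fast in a nonresonant direction. It sees only the mean of the potential $2|v|^2$, and its envelope solves the resonant system, in which the cascade of [8] takes place.

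There is no dispersive decay on the torus, and errors may grow exponentially in time. We therefore never compare the background with the unperturbed solution. We only show that it keeps a polynomially small radius of analyticity. This confines the whole solution, up to an exponentially small tail, to a finite set of frequencies on which the packet cannot resonate with the background.

The multiphase description in the Wiener algebra is in the spirit of [5]. The almost conserved analytic energy is in the spirit of [16]. The Baire argument is Hani's.

## 2. The resonant system

Identify $\mathbb Z^2$ with $\mathbb Z[i]$, so that $n\cdot n'=\operatorname{Re}(n\overline{n'})$. A *parallelogram* is a quadruple with $n_1-n_2+n_3=n_4$. Its sides are $n_1-n_2$ and $n_3-n_2$, and we put

$$\Omega=|n_1|^2-|n_2|^2+|n_3|^2-|n_4|^2=-2(n_1-n_2)\cdot(n_3-n_2).$$

Let $\kappa=1$, $0$ or $-1$ according as neither side, exactly one side, or both sides vanish.

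Put $M=\|u\|_{L^2}^2$ and $\hat u(t,n)=e^{-i(|n|^2+2M)t}b_n(t)$. Then (1) becomes

$$i\dot b=\mathcal N_t(b),\qquad \mathcal N_t(b)_{n_4}=\sum_{n_1-n_2+n_3=n_4}\kappa\,e^{-i\Omega t}\,b_{n_1}\overline{b_{n_2}}b_{n_3}. \tag{3}$$

Let $\mathcal R$ be the part of this sum with $\Omega=0$. A *finite resonant solution* is a solution of $i\dot r=\mathcal R(r)$ on all of $\mathbb Z^2$ that is supported in a fixed finite set. Write $|r|_s^2=\sum_\lambda|\lambda|^{2s}|r_\lambda|^2$.

We quote two results, which are quantitative forms of the construction in [8]. Our sign convention differs from that of [8, 12] by complex conjugation.

**(A) The frequency set** ([11, §7]). Let $0<s<1$. There is $C>1$ such that, for arbitrarily large $J$, there are disjoint sets $\Lambda_1,\dots,\Lambda_J\subset\mathbb Z^2$ of cardinality $2^{J-1}$ with the following properties.

1. Each $\Lambda_k\cup\Lambda_{k+1}$ is partitioned into rectangles with one diagonal pair in $\Lambda_k$ and the other in $\Lambda_{k+1}$.
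2. Suppose that $\beta$ solves
$$i\dot\beta_k=-|\beta_k|^2\beta_k+2\overline{\beta_k}\,(\beta_{k-1}^2+\beta_{k+1}^2),\qquad \beta_0=\beta_{J+1}=0. \tag{4}$$
Then the sequence equal to $\beta_k$ on $\Lambda_k$, and to zero elsewhere, is a finite resonant solution.
3. The sums $S_k=\sum_{\lambda\in\Lambda_k}|\lambda|^{2s}$ satisfy $S_{J-1}\ge C^{-1}2^{(1-s)J}S_3$.
4. Every $\lambda\in\bigcup_k\Lambda_k$ satisfies $1\le|\lambda|\le\exp(C^J)$.

**(B) The toy-model orbit** ([12, Theorem 3]; see also [11, §7]). For all large $J$, system (4) has a solution with $\sum_k|\beta_k|^2=1$, and there is a time $0<T_0\le CJ^2$, such that

$$|\beta_3(0)|\ge\tfrac12,\qquad |\beta_k(0)|\le2^{-J}\ \ (k\ne3),\qquad |\beta_{J-1}(T_0)|\ge\tfrac12 .$$

**Lemma 4.** Let $0<s<1$. There is $B\ge1$ such that, for arbitrarily large $K$, there is a finite resonant solution $r$ on an interval $[0,\tau]$, supported in a set $\{1\le|\lambda|\le L\}$, with

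$$\sup_t\|r(t)\|_{\ell^1}\le1,\qquad |r(\tau)|_s\ge K^2|r(0)|_s,\qquad \tau+\log L+|r(0)|_s^{-1}\le K^B .$$

*Proof.* Let $\mu=(J2^{J-1})^{-1}$. Put $r_\lambda(t)=\mu\beta_k(\mu^2t)$ on $\Lambda_k$, and $\tau=T_0\mu^{-2}$. The $\ell^1$ bound is immediate.

In a rectangle, $|n_1|^2+|n_3|^2=|n_2|^2+|n_4|^2$. Property 1 therefore gives $S_{k\pm1}\le2S_k$, and so $S_k\le2^JS_3$. For large $J$ it follows that

$$\mu^2/4\le|r(0)|_s^2\le2\mu^2S_3,\qquad |r(\tau)|_s^2\ge\mu^2S_{J-1}/4 .$$

Take $K=2^{(1-s)J/8}$ and use properties 3 and 4. ∎

## 3. Decoupling from an arbitrary background

For a large integer $N$, set

$$z=N^4+iN^2,\qquad p=N^3-iN.$$

The packet will have frequencies $p+z\lambda$. The map $\lambda\mapsto p+z\lambda$ is a similarity, so it preserves rectangles.

**Theorem 5.** Fix a trigonometric polynomial $v_0$ and a number $0<\gamma<1/6$. Let $N\to\infty$ along a sequence of integers. For each $N$, let $r$ be a finite resonant solution on $[0,\tau]$, supported in $\{|\lambda|\le L\}$, with $\sup_t\|r(t)\|_{\ell^1}\le1$. Assume that

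$$1\le L\le N^{o(1)},\qquad \tau=o(\log N),\qquad N^{-\gamma}\le\varepsilon\le1 .$$

Let $b$ be the solution of (3) corresponding to

$$u(0,x)=v_0(x)+\varepsilon\sum_\lambda r_\lambda(0)\,e^{i(p+z\lambda)\cdot x}. \tag{5}$$

Put $T=\tau\varepsilon^{-2}$. Then, for all large $N$,

$$\sup_{0\le t\le T}\ \sum_{|\lambda|\le L}\big|b_{p+z\lambda}(t)-\varepsilon r_\lambda(\varepsilon^2t)\big|\le2\varepsilon N^{-2/3}. \tag{6}$$

In the proof, constants $C$ depend only on $v_0$. We write $X\lessapprox Y$ if $X\le N^{o(1)}Y$, uniformly in times and frequencies. Thus $T+1\lessapprox N^{2\gamma}$. Set

$$R=\frac{N^{1/3}}{4L}=N^{1/3-o(1)} .$$

### 3.1. Labels and divisors

We label frequencies by elements $\xi=(m,\nu,j)$ of the group $\Gamma=\mathbb Z[i]\times\mathbb Z[i]\times\mathbb Z$. Define

$$\pi\xi=m+z\nu+pj,\qquad \omega(\xi)=\frac{\langle m\rangle}{R}+\frac{|\nu|}{L}+|j|,\qquad G=\{\xi:\omega(\xi)\le R\}.$$

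The function $\omega$ is even and subadditive.

**Lemma 6.** Let $\alpha=(m,\nu,j)$ and $\alpha'=(m',\nu',j')$ be nonzero, with $\omega(\alpha),\omega(\alpha')\le2R$. Suppose that $|\pi\alpha\cdot\pi\alpha'|<N/2$. Then $j=j'=0$. Moreover, $\nu$ and $\nu'$ are either both zero, or both nonzero and orthogonal.

*Proof.* Put

$$U=j'\nu+j\nu',\qquad Y=\nu\overline{m'}+\nu'\overline m,\qquad Z=j\overline{m'}+j'\overline m .$$

Expanding the scalar product gives

$$\pi\alpha\cdot\pi\alpha'=(\nu\cdot\nu')|z|^2+jj'|p|^2+\operatorname{Re}(Uz\bar p+Yz+Zp)+m\cdot m' .$$

Denote real and imaginary parts by subscripts $1$ and $2$. Since $z\bar p=N^7-N^3+2iN^5$, this equals

$$\begin{aligned}&(\nu\cdot\nu')(N^8+N^4)+U_1(N^7-N^3)+jj'(N^6+N^2)-2U_2N^5\\&\qquad+Y_1N^4+Z_1N^3-Y_2N^2+Z_2N+m\cdot m'.\end{aligned} \tag{7}$$

We have $|m|\le2R^2$, $|\nu|\le2RL$ and $|j|\le2R$, and likewise for $\alpha'$. So each of $\nu\cdot\nu'$, $jj'$, $U$, $Y$, $Z$ has modulus at most $8R^3L^2\le N/8$.

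Regard (7) as a polynomial in $N$ with integer coefficients. The coefficients of $N,\dots,N^8$ have modulus at most $N/4$. The constant term has modulus at most $4R^4\le N^2/8$. If the degree were $d\ge2$, the modulus of (7) would be at least

$$N^d-\frac N4\cdot2N^{d-1}-\frac{N^2}{8}\ge\frac N2 .$$

So the degree is at most one. Reading the coefficients from the top, we obtain

$$\nu\cdot\nu'=jj'=0,\qquad U=Y=0,\qquad Z_1=0 .$$

Suppose $j\ne0$. Then $j'=0$, and $U=0$ gives $\nu'=0$. Hence $m'\ne0$. Now $Y=0$ gives $\nu=0$, and $Z_1=0$ gives $m'=ik$ with $k$ a nonzero integer. Therefore

$$|\pi\alpha\cdot\pi\alpha'|=|k|\,|\operatorname{Im}m-jN|\ge N-2R^2\ge N/2,$$

a contradiction. Thus $j=0$, and by symmetry $j'=0$.

If $\nu'=0$, then $m'\ne0$, and $Y=0$ forces $\nu=0$. By symmetry, $\nu$ and $\nu'$ vanish together. ∎

Taking $\alpha'=\alpha$ shows that $\pi\alpha\ne0$ whenever $\alpha\ne0$ and $\omega(\alpha)\le2R$. Hence $\pi$ is injective on $G$.

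Call a label in $G$ *low* if $\nu=0$ and $j=0$, and *high* otherwise. Denote the two sets of labels by $G_0$ and $G_1$. We identify $G_0$ with $\{m:\langle m\rangle\le R^2\}$.

For a parallelogram of labels, define $\kappa$ from its sides in $\Gamma$, and $\Omega$ from its image under $\pi$. This defines $\mathcal N_t$ and $\mathcal R$ for sequences on $\Gamma$.

A parallelogram in $G$ is *mixed* if $\kappa\ne0$ and it has both low and high vertices. Its sides are then nonzero. It is *fast* if $|\Omega|\ge N$, and *slow* otherwise. We shall use two facts.

- **(M1)** In a mixed parallelogram, at least one of $\xi_1,\xi_2,\xi_3$ is high. Indeed, three low vertices force the fourth to be low.
- **(M2)** A slow mixed parallelogram has exactly one low vertex, and all its vertices have $j=0$. This follows from Lemma 6, applied to the two sides issuing from a low vertex.

### 3.2. A finite system

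Let $a(t)$, supported in $G$, solve

$$i\dot a=\mathbf 1_G\,\mathcal N_t(a). \tag{8}$$

Its datum is $\hat v_0(m)$ at $(m,0,0)$, is $\varepsilon r_\lambda(0)$ at $(0,\lambda,1)$, and is zero elsewhere. This finite system conserves the $\ell^2$ norm, so its solution is global.

Write

$$a=v+g+h .$$

Here $v=\mathbf 1_{G_0}a$. The sequence $g$ equals $\varepsilon r_\lambda(\varepsilon^2t)$ at $(0,\lambda,1)$ and vanishes elsewhere. Thus $h$ is supported in $G_1$, $h(0)=0$, and $i\dot g=\mathcal R(g)$.

Put $w_\xi=e^{\omega(\xi)}$ and

$$\|a\|_W=\sum_\xi w_\xi|a_\xi|,\qquad \|a\|_X^2=\sum_\xi\langle m\rangle^2w_\xi^2|a_\xi|^2 .$$

Let $\mathcal T(a,a',a'')_\xi=\sum_{\xi_1-\xi_2+\xi_3=\xi}|a_{\xi_1}a'_{\xi_2}a''_{\xi_3}|$. Subadditivity and Young's inequality give

$$\|\mathcal T(a,a',a'')\|_W\le\|a\|_W\|a'\|_W\|a''\|_W,\qquad \|\mathcal T(a,a,a)\|_X\le3\|a\|_X\|a\|_W^2. \tag{9}$$

We also have

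$$\|v\|_W\le C\sqrt{\log N}\,\|v\|_X,\qquad \|h\|_X\le R^2\|h\|_W,\qquad \|g\|_X+\|g\|_W+\|\dot g\|_W\le C\varepsilon. \tag{10}$$

The first bound is Cauchy–Schwarz. The last holds because $m=0$ and $\omega\le3$ on the support of $g$.

Define the analytic energy of the background by

$$\mathcal E(t)=\|v(t)\|_X^2+\frac12\int_{\mathbb T^2}|V|^4,\qquad V(t,x)=\sum_{m\in G_0}v_m(t)\,e^{i(m\cdot x-|m|^2t)} .$$

Then $\mathcal E(0)\le C$. We claim that, for large $N$,

$$\mathcal E(t)\le\mathcal E(0)+1,\qquad \|h(t)\|_W\le\varepsilon N^{-2/3} \tag{11}$$

on $[0,T]$. By continuity, it suffices to assume (11) on an interval $[0,t_*]\subset[0,T]$ and to prove strict inequalities there.

Under this assumption, (9), (10) and (M1) give

$$\|a\|_X\le C,\quad \|a\|_W\le C\sqrt{\log N},\quad \|\dot a\|_X+\|\dot a\|_W\lessapprox1,\quad \|\mathbf 1_{G_1}\dot a\|_W\lessapprox\varepsilon. \tag{12}$$

Let $I\subset[0,t_*]$ be an interval of length at most one. For a scalar function $f$, put

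$$[f]=\sup_I|f|+\int_I|\dot f| .$$

Then $[f_1f_2]\le[f_1][f_2]$. Integration by parts gives, for every integer $\Omega$,

$$\Big|\int_Ie^{-i\Omega t}f\,dt\Big|\le\frac{3[f]}{\langle\Omega\rangle}. \tag{13}$$

Put $A_\xi=[a_\xi]$. For any $t_0\in I$ we have $A_\xi\le|a_\xi(t_0)|+2\int_I|\dot a_\xi|$. Minkowski's inequality and (10)–(12) yield

$$\|A\|_X+\|A\|_W\lessapprox1,\qquad \|\mathbf 1_{G_1}A\|_W\lessapprox\varepsilon. \tag{14}$$

Let $F^{\rm f}$ and $F^{\rm s}$ be the contributions of the fast and the slow mixed parallelograms to the right side of (8). By (M1), (9), (13) and (14),

$$\Big\|\int_IF^{\rm f}\,dt\Big\|_W\lessapprox\frac{\varepsilon}{N}. \tag{15}$$

By (M2), no slow mixed parallelogram meets the support of $g$, and at least two of its three inputs are high. Hence

$$\|F^{\rm s}\|_W\le3\|v\|_W\|h\|_W^2+\|h\|_W^3\lessapprox\varepsilon N^{-4/3}. \tag{16}$$

### 3.3. The packet

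The sequence $\mathcal N_t(g)$ is supported on labels $(0,\lambda,1)$ with $|\lambda|\le3L$. These lie in $G_1$. Therefore

$$i\dot h=\mathbf 1_{G_1}\big(\mathcal N_t(g+h)-\mathcal N_t(g)\big)+\big(\mathcal N_t(g)-\mathcal R(g)\big)+\mathbf 1_{G_1}(F^{\rm f}+F^{\rm s}).$$

The first term has $W$ norm at most $C\varepsilon^2\|h\|_W$, with no logarithmic loss.

In the second term every $\Omega$ is a nonzero multiple of $|z|^2$. By (10) and (13), its integral over $I$ has $W$ norm at most $C\varepsilon^3/N$.

The third term is controlled by (15) and (16). Summing over at most $T+1$ intervals, we get

$$\|h(t)\|_W\le C\varepsilon^2\int_0^t\|h(t')\|_W\,dt'+\varepsilon N^{2\gamma-1+o(1)} .$$

The Gronwall factor is at most $e^{C\tau}=N^{o(1)}$. Hence

$$\|h(t)\|_W\lessapprox\varepsilon N^{2\gamma-1}.$$

Since $\gamma<1/6$, this strictly improves the second inequality in (11).

### 3.4. The background

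The low modes solve

$$i\dot v=\mathbf 1_{G_0}\big(\mathcal N_t(v)+F^{\rm f}+F^{\rm s}\big).$$

Without the forcing terms, this is a Galerkin truncation of (1), up to a phase rotation. That flow conserves $\|V\|_{H^1}^2+\frac12\int|V|^4$. Put $\Phi(m)=\langle m\rangle^2(w_m^2-1)$. The chain rule then gives

$$\dot{\mathcal E}=2\operatorname{Im}\sum_{m\in G_0}\Phi(m)\,\overline{v_m}\,\mathcal N_t(v)_m+2\operatorname{Im}\sum_{m\in G_0}\overline{q_m}\,(F^{\rm f}_m+F^{\rm s}_m), \tag{17}$$

where

$$q_m=\frac{\partial\mathcal E}{\partial\overline{v_m}}=\langle m\rangle^2w_m^2v_m+\sum_{m_1-m_2+m_3=m}e^{-i\Omega t}\,v_{m_1}\overline{v_{m_2}}v_{m_3}.$$

We show that each term of (17) has integral $\lessapprox N^{-1/3}$ over $I$.

**The forcing term.** In the sum defining $q_m$,

$$[e^{-i\Omega t}]\le1+|\Omega|\le9R^2\max_{k\le3}\langle m_k\rangle .$$

Using $\sup_m\langle m\rangle w_mA_m\le\|A\|_X$, we obtain

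$$[q_m]\le R^2w_m\|A\|_X+27R^2\|A\|_X\|A\|_W^2\lessapprox R^2w_m .$$

Apply (13) to each fast parallelogram, with $f=\overline{q_m}\,a_{\xi_1}\overline{a_{\xi_2}}a_{\xi_3}$, and use (16) for the slow ones. This gives

$$\Big|\int_I\sum_m\overline{q_m}(F^{\rm f}_m+F^{\rm s}_m)\,dt\Big|\lessapprox\frac{R^2}{N}\|\mathcal T(A,A,A)\|_W+R^2N^{-4/3}\lessapprox N^{-1/3}. \tag{18}$$

**The self-interaction term.** By the symmetries of a parallelogram, the first term of (17) equals

$$-\frac12\operatorname{Im}\sum_{m_1-m_2+m_3=m_4}\kappa\,D\,e^{-i\Omega t}\,v_{m_1}\overline{v_{m_2}}v_{m_3}\overline{v_{m_4}}, \tag{19}$$

where $D=\Phi(m_1)-\Phi(m_2)+\Phi(m_3)-\Phi(m_4)$.

**Lemma 7.** With $\mu=\max_k\langle m_k\rangle$,

$$|D|\le\frac6R\Big(\mu|\Omega|+\prod_{k=1}^4\langle m_k\rangle\Big)\prod_{k=1}^4w_{m_k}.$$

*Proof.* Put $y_k=\langle m_k\rangle^2$. By symmetry we may assume that $y_1=\mu^2$ and $y_2\ge y_4$. We have $\Phi(m_k)=\phi(y_k)$, where $\phi(y)=y(e^{2\sqrt y/R}-1)$. For $y\le\mu^2$,

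$$0\le\phi'(y)\le3\mu R^{-1}e^{2\mu/R}.$$

Since $\mu\le\langle m_2\rangle+\langle m_3\rangle+\langle m_4\rangle$, we have $e^{2\mu/R}\le\prod_kw_{m_k}$. Therefore

$$|D|\le\frac{3\mu}{R}\big(y_1-y_2+|y_3-y_4|\big)\prod_kw_{m_k}.$$

If $y_3\ge y_4$, the expression in parentheses equals $\Omega$. Otherwise it equals $\Omega+2(y_4-y_3)$, which is at most $|\Omega|+2\langle m_2\rangle\langle m_4\rangle$. ∎

The next lemma is Bourgain's counting argument [1].

**Lemma 8.** For every nonnegative sequence $f$ supported in $G_0$,

$$\sum_{m_1-m_2+m_3=m_4}\frac{f_{m_1}f_{m_2}f_{m_3}f_{m_4}}{\langle\Omega\rangle}\lessapprox\|f\|_{\ell^2}^4 .$$

*Proof.* Let $P(n,l)$ be the sum of $f_{m_1}f_{m_3}$ over the pairs in $G_0$ with $m_1+m_3=n$ and $|m_1|^2+|m_3|^2=l$. Such pairs satisfy

$$|2m_1-n|^2=2l-|n|^2\le4R^4 .$$

By the divisor bound for sums of two squares, there are at most $N^{o(1)}$ of them. Cauchy–Schwarz gives $\sum_{n,l}P(n,l)^2\lessapprox\|f\|_{\ell^2}^4$.

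The sum of $f_{m_1}f_{m_2}f_{m_3}f_{m_4}$ over the parallelograms with $\Omega=k$ is

$$\sum_{n,l}P(n,l)P(n,l-k)\le\sum_{n,l}P(n,l)^2 .$$

Summing $\langle k\rangle^{-1}$ over $|k|\le2R^4$ costs a factor $C\log N$. ∎

By (13) and Lemma 7, the integral of (19) over $I$ is bounded in modulus by

$$\frac CR\sum\mu\prod_kw_{m_k}A_{m_k}+\frac CR\sum\frac1{\langle\Omega\rangle}\prod_k\langle m_k\rangle w_{m_k}A_{m_k},$$

where both sums run over parallelograms in $G_0$. The first sum is at most $4\|A\|_X\|A\|_W^3$. By Lemma 8, the second is $\lessapprox\|A\|_X^4$. By (14), the total is $\lessapprox R^{-1}\lessapprox N^{-1/3}$.

Combining this with (18) and summing over at most $T+1$ intervals gives

$$|\mathcal E(t)-\mathcal E(0)|\lessapprox N^{2\gamma-1/3}.$$

This strictly improves the first inequality in (11). Hence (11) and (12) hold on all of $[0,T]$.

### 3.5. Removing the truncation

For a sequence $f$ on $\Gamma$, put $(\pi_*f)_n=\sum_{\pi\xi=n}f_\xi$. Since $\pi$ is injective on $G$, it preserves $\kappa$ for every parallelogram with $\xi_1,\xi_2,\xi_3\in G$. Thus $\mathcal N_t(\pi_*a)=\pi_*\mathcal N_t(a)$.

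Outside $G$ we have $w_\xi>e^R$. By (8), (9) and (12),

$$\|i\partial_t\pi_*a-\mathcal N_t(\pi_*a)\|_{\ell^1}\le\|\mathbf 1_{\Gamma\setminus G}\,\mathcal N_t(a)\|_{\ell^1}\le e^{-R}\|a\|_W^3\le Ce^{-R}(\log N)^{3/2}.$$

The exact solution is smooth, so $b\in C^1(\mathbb R;\ell^1)$. Also $b(0)=\pi_*a(0)$. Let $d(t)=\|b(t)-\pi_*a(t)\|_{\ell^1}$. As long as $d\le1$, (12) gives

$$d(t)\le C\log N\int_0^td(t')\,dt'+CTe^{-R}(\log N)^{3/2}.$$

Since $\gamma<1/6$, we have $(T+1)\log N=o(R)$. Gronwall's lemma and continuity give

$$d(t)\le e^{-R/2}\le\varepsilon N^{-2/3}\qquad(0\le t\le T).$$

Together with the bound on $h$ in (11), this proves (6) and Theorem 5. ∎

## 4. Proofs of the main theorems

### Proof of Theorem 1

Let $B$ be given by Lemma 4, and set $c=1/(4B)$. Trigonometric polynomials are dense in $H^s$. It therefore suffices to fix one, $v_0$, and to find data tending to $v_0$ for which $\|u(T)\|_{H^s}/\ell(T)\to\infty$.

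Let $K\to\infty$ along the values provided by Lemma 4, with the corresponding $r,\tau,L$. Choose any integer $N$ with

$$\exp(K^{2B})\le N\le2\exp(K^{2B}), \tag{20}$$

and put

$$\varepsilon=\big(K\,|z|^s\,|r(0)|_s\big)^{-1}.$$

Then $L\le N^{o(1)}$ and $\tau=o(\log N)$. Since $K^{-B}\le|r(0)|_s\le L^s$, we have $\varepsilon=N^{-4s+o(1)}$. Because $s<1/24$, we may choose $\gamma$ with $4s<\gamma<1/6$. Theorem 5 then applies to the datum (5).

For $|\lambda|\ge1$ and large $N$,

$$\tfrac12|z||\lambda|\le\langle p+z\lambda\rangle\le3|z||\lambda| .$$

Hence

$$\|u(0)-v_0\|_{H^s}\le3\varepsilon|z|^s|r(0)|_s=3/K .$$

At time $T=\tau\varepsilon^{-2}$, estimate (6) gives

$$\|u(T)\|_{H^s}\ge\tfrac12\varepsilon|z|^s\big(|r(\tau)|_s-2L^sN^{-2/3}\big)\ge\frac K2-N^{-2/3+o(1)}\ge\frac K3 .$$

Finally, $T\le N$, so $\ell(T)\le(2K^{2B})^c\le2K^{1/2}$. Thus

$$\|u(T)\|_{H^s}/\ell(T)\ge K^{1/2}/6\longrightarrow\infty .\qquad∎$$

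### Proof of Theorem 2

For $n\ge1$, let $\mathcal U_n$ be the set of data in $H^s$ whose solution satisfies $\|u(t)\|_{H^s}>n\ell(t)$ at some time $t\ge0$. This set is open by well-posedness, and dense by Theorem 1. By Baire's theorem, $\mathcal U=\bigcap_n\mathcal U_n$ is a dense $G_\delta$ set.

Solutions are bounded in $H^s$ on compact time intervals. So the first limit superior in (2) is infinite for data in $\mathcal U$. The map $u(t)\mapsto\overline{u(-t)}$ preserves solutions. Intersecting $\mathcal U$ with its complex conjugate therefore gives (2). ∎

### Proof of Theorem 3

For every $\theta>0$ the equation is locally well-posed in $H^s$, $s>0$. This is Bourgain's argument [1], combined with the Strichartz estimates of Bourgain and Demeter [3] on rectangular tori. Smooth solutions are global by conservation of energy.

For fixed smooth data, the solution at a fixed time depends continuously on $\theta$ in $H^2$. This follows from Duhamel's formula and Gronwall's lemma, because $H^2$ is an algebra and the linear group is strongly continuous in $(t,\theta)$.

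First let $\theta=P/Q$ with $P,Q$ positive integers. The map

$$u\longmapsto Q\,u(Q^2t,\,Qx_1,\,Px_2)$$

identifies the solutions for this $\theta$ with the solutions of (1) whose Fourier support lies in $Q\mathbb Z\times P\mathbb Z$. The corresponding $H^s$ norms are equivalent. All the frequencies $p+z\lambda$ lie in $N\mathbb Z^2$. Choosing $N$ in (20) divisible by $PQ$ therefore proves Theorem 1 for this $\theta$, with the same $c$.

Now fix a countable dense set $\mathcal D\subset H^s$ of trigonometric polynomials. For $v_0\in\mathcal D$ and $n\ge1$, let $O(v_0,n)$ be the set of $\theta$ for which some smooth solution satisfies

$$\|u(0)-v_0\|_{H^s}<1/n,\qquad \|u(t)\|_{H^s}>n\ell(t)\ \text{ for some }t\ge0 .$$

This set is open and contains the positive rationals. Hence $\Theta=\bigcap_{v_0,n}O(v_0,n)$ is a dense $G_\delta$ set.

Fix $\theta\in\Theta$. For each $n$, consider the data whose solution exists on $[0,n]$ and has norm greater than $n\ell(t)$ at some time $t\ge0$ of its lifespan. This set is open by local well-posedness, and dense by the definition of $\Theta$. Intersect these sets over $n$, and use time reversal as in the proof of Theorem 2. ∎
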